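\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}

\begin{document}

\title[The generic isomorphism problem]{The isomorphism problem for generic measure-preserving transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the isomorphism problem for generic measure-preserving transformations has a well-defined Borel complexity: isomorphism on the comeager class of transformations with a cyclic approximation of speed $o(1/q^2)$ is Borel reducible to isomorphism on every non-meager Borel set. This relation lies above equality of countable sets of reals and above equality modulo any analytic P-ideal. In particular, no non-meager Borel set of transformations is classifiable by an action of a CLI group, which settles the generic form of a question of Le Ma\^{i}tre. On the other hand, generic transformations do have abelian invariants. We construct a Borel isomorphism invariant with values in $\mathbb R^\N/c_0$ which takes each value only on a meager set, and we show that there is no such invariant with values in $\mathbb R^\N/\ell^p$.
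\end{abstract}
\maketitle

\section{Introduction}

The two classical classification theorems of ergodic theory, due to Halmos and von Neumann for discrete spectrum and to Ornstein for Bernoulli shifts, concern meager subsets of the group $G={\rm Aut}(X,\mu)$ of measure-preserving transformations. This paper is about the classification of the typical element of $G$, in the sense of Baire category.

For equivalence relations $E$ and $F$, we write $E\leq_B F$ if there is a \textbf{Borel reduction}, that is, a Borel map $f$ with $xEy\Leftrightarrow f(x)Ff(y)$. We write $\cong_C$ for the isomorphism relation on a set $C\subset G$. An \textbf{invariant} with values in $F$ is a Baire measurable map $f$ on $G$ such that $T\cong S$ implies $f(T)Ff(S)$. It is \textbf{generically trivial} if it sends a comeager set into a single $F$-class. A Polish group is \textbf{CLI} if it has a compatible complete left-invariant metric, and \textbf{TSI} if it has a compatible two-sided invariant metric. Abelian Polish groups and full groups are TSI, and TSI groups are CLI.

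Foreman, Rudolph and Weiss \cite{FRW} showed that isomorphism of ergodic transformations is not Borel, and Sabok conjectured that isomorphism is a complete orbit equivalence relation (see \cite[\S4.1]{OPEN}). However, it is also shown in \cite{FRW} that isomorphism is Borel on the comeager class of rank-one transformations. So discarding a meager set makes the problem strictly easier, and lower bounds for the whole relation need not apply to generic transformations. The main known lower bound that does apply is the turbulence theorem of Foreman and Weiss \cite{FW}: every invariant given by countable structures is generically trivial.

Allison and Panagiotopoulos \cite{AP} introduced \textbf{unbalancedness}, an analogue of turbulence which forces every invariant with values in an orbit equivalence relation of a TSI group to be generically trivial. Le Ma\^{i}tre \cite[\S4.2]{OPEN} asked whether isomorphism reduces to conjugacy in a full group, and whether the conjugacy action of $G$ is unbalanced. Peng \cite{Peng} answered both questions in the negative. His first answer uses the meager class of transformations with discrete spectrum, and his second shows that the criterion of \cite{AP} does not apply. This leaves open the two questions that unbalancedness would have decided.

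\begin{ques}\label{Q1}
Is there a comeager set on which isomorphism is Borel reducible to an action of a TSI group?
\end{ques}

\begin{ques}\label{Q2}
Is every invariant given by an action of a TSI group generically trivial?
\end{ques}

We answer both. Our main theorem addresses a more basic issue: a priori, the problem could keep getting easier as more meager sets are discarded. We show that this process stops, at a classical class. Let $\K$ be the set of transformations admitting a cyclic approximation with speed $o(1/q^2)$ in the sense of Katok and Stepin \cite{KS}; see Definition \ref{defK}. It is an invariant dense $G_\delta$ set of rank-one transformations.

\begin{theorem}\label{main}
For every non-meager Borel set $C\subset G$ we have ${\cong_\K}\leq_B{\cong_C}$. In particular, the relations $\cong_C$, for $C$ a non-meager Borel subset of $\K$, are all Borel bireducible.
\end{theorem}

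Thus the generic isomorphism problem has a Borel degree, that of $\cong_\K$. The analogous stability was proved for the relation $=^+$, equality of countable sets of reals, by Kanovei, Sabok and Zapletal \cite{KSZ}, and for its finite jumps by Shani \cite{Shani}.

The next theorem shows that this degree is large. For an ideal $I$ on $\N$ containing the finite sets, let $x\,E_I\,y$ mean $x\Delta y\in I$. The relations $E_I$ with $I$ an analytic P-ideal include, up to bireducibility, the coset relations of $\ell^1$ and $c_0$ in $\mathbb R^\N$ (see \cite{Kanovei}).

\begin{theorem}\label{lower}
Let $C\subset G$ be a non-meager Borel set.
\begin{enumerate}
\item ${=^+}\leq_B{\cong_C}$. Consequently, $\cong_C$ is not Borel reducible to the orbit equivalence relation of any Borel action of a CLI group.
\item $E_I\leq_B{\cong_C}$ for every analytic P-ideal $I$.
\end{enumerate}
\end{theorem}

So Question \ref{Q1} has a negative answer. In view of this and of \cite{FW}, one might expect a positive answer to Question \ref{Q2}. We confirm this for $\ell^p$.

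\begin{theorem}\label{lp}
For $1\leq p\leq\infty$, every invariant with values in $\mathbb R^\N/\ell^p$ is generically trivial.
\end{theorem}

In general, however, the answer is negative, already for an abelian group.

\begin{theorem}\label{positive}
There is a Borel map $f:G\to[0,1]^\N$ such that
\begin{enumerate}
\item $f(T)-f(S)\in c_0$ whenever $T\cong S$, and also whenever $T$ and $S$ belong to a certain comeager set and are not disjoint;
\item the preimage under $f$ of every coset of $c_0$ is meager.
\end{enumerate}
\end{theorem}

By \cite[Theorem 1.3]{AP}, this implies Peng's theorem that the conjugacy action is not unbalanced. It shows that the conclusion of the criterion fails as well as its hypothesis.

Theorem \ref{main} is proved in Section \ref{transfer}. We build a single cocycle for which the skew product with \emph{every} element of $\K$ lies in a prescribed invariant comeager set and remembers its fiber. The construction also works for actions of some other abelian groups, and Sections \ref{cli} and \ref{ideals} use it to prove Theorem \ref{lower}. Section \ref{trivial} proves Theorem \ref{lp}. The last two sections prove Theorem \ref{positive}, using a triangle inequality for joinings.

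We do not know whether isomorphism of all rank-one transformations is Borel reducible to $\cong_\K$. The invariant in Theorem \ref{positive} comes from a compactness argument, and we have no explicit formula for it.

\section{Preliminaries}

\subsection{The weak topology and cocycles}
We take $X=2^\N$ with the coin-tossing measure $\mu$, and let $\pr_m:X\to2^m$ be the projection to the first $m$ coordinates. The weak topology of $G$ is generated by the maps sending $T$ to the law of $(\pr_m,\pr_m\circ T)$. Fix a compatible complete metric $d$ on $G$. Laws on finite sets are compared in total variation. A map from a probability space to a finite set is \textbf{uniform} if its law is uniform.

A subset of $G$ is \textbf{invariant} if it is closed under conjugation. For invariant $D$, the statement $R\in D$ makes sense for a transformation $R$ of any standard atomless probability space. We use two standard facts (see \cite[Chapter I]{Global}). Every aperiodic transformation has a dense conjugacy class, so an invariant set with the Baire property is meager or comeager. Cyclic permutations of the cylinders of length $m$, taken over all $m\geq m_0$, are dense in $G$ for every $m_0$.

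For a countable abelian group $\Gamma$, let $L^0(X,\Gamma)$ be the Polish space of measurable maps $X\to\Gamma$, with metric $\mu(\varphi\neq\varphi')$. Put
$$
\partial_T\psi=\psi\circ T-\psi,\qquad \varphi^{(m)}=\varphi+\varphi\circ T+\dots+\varphi\circ T^{m-1}.
$$
Both are jointly continuous in $T$ and the function. If $T$ is aperiodic, the coboundaries $\partial_T\psi$ are dense, by Rokhlin's lemma. For a finite abelian group $F$ and $c\in L^0(X,F)$, let $T\ltimes c$ be the transformation $(x,u)\mapsto(Tx,u+c(x))$ of $X\times F$.

We need the following theorem of Ageev \cite{Ageev}; a proof is also given in \cite{Melleray}. For every finite abelian group $F$, the generic transformation extends to a free action of $\Z\times F$.

\begin{lemma}\label{ageev}
If $D\subset G$ is invariant and comeager and $F$ is a finite abelian group, then $\{(T,c):T\ltimes c\in D\}$ is dense in $G\times L^0(X,F)$.
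\end{lemma}
\begin{proof}
Some ergodic element of $D$ commutes with a free action of $F$. Choosing a fundamental domain, we write it as $S\ltimes c$ with $S$ ergodic. For $g\in G$ and $b\in L^0(X,F)$, the pair $(gSg^{-1},c\circ g^{-1}+\partial_{gSg^{-1}}b)$ gives an isomorphic extension, and these pairs are dense.
\end{proof}

\subsection{Non-meager sets}

\begin{lemma}\label{select}
For every non-meager Borel $C\subset G$ there are an invariant dense $G_\delta$ set $D$ and a Borel map $s:D\to C$ with $s(T)\cong T$ for all $T\in D$.
\end{lemma}
\begin{proof}
The set $D_0$ of all $T$ such that $\{g:gTg^{-1}\in C\}$ is non-meager is Borel and invariant. It is non-meager by the Kuratowski--Ulam theorem, hence comeager. Take a dense $G_\delta$ set $D_1\subset D_0$, and let $D$ consist of those $T$ with $gTg^{-1}\in D_1$ for comeager many $g$. This is an invariant dense $G_\delta$ subset of $D_0$. Uniformization of Borel sets with non-meager sections \cite[\S18.B]{Kechris} gives $s$.
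\end{proof}

Let $O\subset G$ be open, and let $R$ be a transformation of a standard atomless probability space $W$. A uniform map $\xi:W\to2^m$ is an \textbf{$O$-witness} for $R$ if, for some $\delta>0$, the set $O$ contains every $S$ for which the law of $(\pr_m,\pr_m\circ S)$ is within $\delta$ of the law of $(\xi,\xi\circ R)$. This is an open condition on the latter law.

\begin{lemma}\label{witness}
Let $D=\bigcap_nO_n$ be invariant, with each $O_n$ open. Then $R\in D$ if and only if, for every $n$, every uniform $\xi_0:W\to2^l$ and every $\epsilon>0$, there is an $O_n$-witness for $R$ whose first $l$ coordinates agree with $\xi_0$ off a set of measure less than $\epsilon$.
\end{lemma}
\begin{proof}
Every uniform map $W\to2^m$ has the form $\pr_m\circ g$ for an isomorphism $g:W\to X$. If $R\in D$, write $\xi_0=\pr_l\circ g$. Since $gRg^{-1}\in O_n$, the map $\pr_m\circ g$ is a witness for large $m$. Conversely, the condition implies that each open set $\{g:gRg^{-1}\in O_n\}$ is dense in the Polish space of isomorphisms $W\to X$. By Baire's theorem some conjugate of $R$ lies in $D$.
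\end{proof}

\subsection{Joinings}
A \textbf{joining} of finitely many probability-preserving systems is an invariant measure on their product with the given marginals. Subscripts denote marginals. Two systems are \textbf{disjoint} if the product measure is their only joining. By del Junco's theorem \cite{dJ}, disjoint pairs are dense in $G\times G$. For a joining $\lambda$ of two systems, let
$$
\theta(\lambda)=\text{the total mass of }\lambda\wedge(\lambda_1\otimes\lambda_2).
$$
Thus $\theta=1$ for the product joining, and $\theta=0$ for a joining singular to it.

\section{Every non-meager set contains the generic problem}\label{transfer}

A finite partition $P$ is \textbf{$\epsilon$-measurable} with respect to a map $\iota$ if, viewed as a function, it agrees with a function of $\iota$ off a set of measure less than $\epsilon$.

\begin{definition}\label{defK}
A transformation $R$ belongs to $\K$ if for every finite partition $P$ and every $\epsilon>0$ there are arbitrarily large $q$ and uniform maps $\iota:X\to\Z/q\Z$ such that $P$ is $\epsilon$-measurable with respect to $\iota$ and
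$\mu(\iota\circ R\neq\iota+1)<\epsilon/q^2$.
\end{definition}

It suffices to consider the partitions $\pr_l$. For fixed $l$, $\epsilon$ and lower bound on $q$, the condition is open, and it holds for cyclic permutations of long cylinders. So $\K$ is an invariant dense $G_\delta$ set.

We work in a slightly more general setting, which is needed in Section \ref{ideals}. A \textbf{scheme} is a countable abelian group $\Gamma$ together with, for each $n\geq1$, a homomorphism $\pi_n$ onto a finite group $F_n$ and a set $Q_n\ni0$ which $\pi_n$ maps bijectively onto $F_n$, such that
$$
e_n(\gamma):=|(Q_n+\gamma)\setminus Q_n|/|Q_n|\to0\quad\text{for every }\gamma\in\Gamma.
$$
Put $\Sigma_n=Q_1+\dots+Q_n$ and $\Sigma_0=\{0\}$.

\begin{definition}\label{well}
A measure-preserving action $\alpha$ of $\Gamma$ on a standard probability space $(Y,\nu)$ is \textbf{well approximable} if for every finite partition $P$ and every $\epsilon>0$ there are arbitrarily large $n$ and uniform maps $\iota:Y\to F_n$ such that $P$ is $\epsilon$-measurable with respect to $\iota$ and
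$$
\nu(\iota\circ\alpha^\gamma\neq\iota+\pi_n\gamma)<\epsilon\quad\text{for all }\gamma\in\Sigma_n.
$$
\end{definition}

Take $\Gamma=\Z$, $F_n=\Z/n\Z$ and $Q_n=\{0,\dots,n-1\}$. Then $\Sigma_n\subset[0,n^2]$, so every element of $\K$ is well approximable.

Well approximable actions are ergodic. Indeed, if an invariant set is within $\epsilon$ of $\iota^{-1}(B)$, then $|B\Delta(B+u)|\leq3\epsilon|F_n|$ for all $u\in F_n$. Averaging over $u$ gives $2b(1-b)\leq3\epsilon$, where $b=|B|/|F_n|$.

\begin{theorem}\label{skew}
Fix a scheme $\Gamma$ and an invariant dense $G_\delta$ set $D\subset G$. There are $T\in G$ and $\varphi\in L^0(X,\Gamma)$ such that the skew products
$$
R_\alpha(x,y)=(Tx,\alpha^{\varphi(x)}y)
$$
satisfy the following for all well approximable actions $\alpha$ and $\alpha'$.
\begin{enumerate}
\item $R_\alpha\in D$.
\item $R_\alpha\cong R_{\alpha'}$ if and only if $\alpha\cong\alpha'$.
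\end{enumerate}
\end{theorem}

The idea is that a coboundary lets us read an almost exact copy of an $F_n$-extension inside $R_\alpha$, however large the error in Definition \ref{well} is compared with the precision that $D$ demands.

\begin{proof}
Write $D=\bigcap_nO_n$ with $O_n$ open and decreasing. Let $(\gamma_n)$ list each element of $\Gamma$ infinitely often. For $l\leq n$ and a map $p:2^n\times F_n\to2^l$, define $\xi_p(x,u)=p(\pr_n(x),u)$ on $X\times F_n$. Let $t_p$ be the distance from the law of $\xi_p$ to the uniform law.

We construct $T_n\in G$, maps $\Psi_n:X\to\Sigma_n$, and open sets $\mathcal U_n\subset G\times L^0(X,\Gamma)$ containing $(T_n,\partial_{T_n}\Psi_n)$. Start with $T_0=\id$, $\Psi_0=0$ and $\mathcal U_0$ the whole space. At stage $n$, consider two conditions on a pair $(S,c)\in G\times L^0(X,F_n)$.
\begin{enumerate}
\item[(a)] For every $l\leq n$ and every $p:2^n\times F_n\to2^l$, there is an $O_n$-witness $\xi'_p$ for $S\ltimes c$ whose first $l$ coordinates agree with $\xi_p$ off a set of measure less than $t_p+1/n$.
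\item[(b)] For some $m\geq1$, each of the three numbers
$$
d(S^m,\id),\qquad\mu(\Psi_{n-1}\circ S^m\neq\Psi_{n-1}),\qquad\mu(c^{(m)}\neq\pi_n\gamma_n)
$$
is less than $1/n$.
\end{enumerate}
Both conditions are open. Since $\xi_p$ can be made uniform by changing it on a set of measure $t_p$, Lemma \ref{witness} shows that (a) holds whenever $S\ltimes c\in D$. So (a) is dense by Lemma \ref{ageev}. To see that (b) is dense, approximate $S$ by a transformation all of whose points have the same large period $m$, and change $c$ on a transversal so that $c^{(m)}=\pi_n\gamma_n$.

Choose a neighborhood $N$ of $T_{n-1}$ and $\eta>0$ such that $(S,\chi)\in\mathcal U_{n-1}$ whenever $S\in N$ and $\mu(\chi\neq\partial_S\Psi_{n-1})<\eta$. There is a pair $(T_n,c_n)$ satisfying (a) and (b), with $T_n\in N$ aperiodic and
$$
\mu(c_n\neq\pi_n\partial_{T_n}\Psi_{n-1})<\eta.
$$
As these conditions are open in $c_n$, we may assume that $c_n=\partial_{T_n}b$ is a coboundary. Fix witnesses $\xi'_p$ for (a) and an integer $m_n$ for (b).

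For $u\in F_n$, there is a unique $\psi_n:X\to Q_n$ with $\pi_n\psi_n=b-\pi_n\Psi_{n-1}+u$. The average over $u$ of $\mu(\psi_n+\gamma_n\notin Q_n)$ is $e_n(\gamma_n)$, so we can fix $u$ for which this measure is at most $e_n(\gamma_n)$. Put
$$
\Psi_n=\Psi_{n-1}+\psi_n,\qquad\varphi_n=\partial_{T_n}\Psi_n.
$$
Then $\Psi_n$ takes values in $\Sigma_n$, and $\pi_n\varphi_n=c_n$. Since $\pi_n$ is injective on $Q_n$, the function $\partial_{T_n}\psi_n$ vanishes wherever $c_n=\pi_n\partial_{T_n}\Psi_{n-1}$. Hence $(T_n,\varphi_n)\in\mathcal U_{n-1}$.

By (b), off a set of measure less than $2/n$, the sum $\varphi_n^{(m_n)}$ equals $\psi_n\circ T_n^{m_n}-\psi_n$ and is sent to $\pi_n\gamma_n$ by $\pi_n$. Where in addition $\psi_n+\gamma_n\in Q_n$, it equals $\gamma_n$. So the following open conditions on $(T,\varphi)$ hold at $(T_n,\varphi_n)$:
\begin{equation}\label{mark}
d(T^{m_n},\id)<1/n,\qquad\mu(\varphi^{(m_n)}\neq\gamma_n)<2/n+e_n(\gamma_n).
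\end{equation}

Choose $\delta_n>0$ such that, for each $p$, every law within $2\delta_n$ of the law of $(\xi'_p,\xi'_p\circ(T_n\ltimes c_n))$ satisfies the condition defining an $O_n$-witness. Let $\mathcal U_n$ be a neighborhood of $(T_n,\varphi_n)$ of diameter less than $1/n$, with closure in $\mathcal U_{n-1}$, such that every $(T,\varphi)\in\mathcal U_n$ satisfies \eqref{mark} and the following:
\begin{enumerate}
\item[(c)] $\mu(\varphi\neq\partial_T\Psi_n)<\delta_n$;
\item[(d)] for each $p$, the law of $(\xi'_p,\xi'_p\circ(T\ltimes\pi_n\varphi))$ is within $\delta_n$ of the law of $(\xi'_p,\xi'_p\circ(T_n\ltimes c_n))$.
\end{enumerate}
This completes the construction. Let $(T,\varphi)$ be the unique point of $\bigcap_n\mathcal U_n$.

\begin{claim}
$R_\alpha\in D$ for every well approximable $\alpha$.
\end{claim}
\begin{proof}
We apply Lemma \ref{witness}. Fix $k$, a uniform $\xi_0:X\times Y\to2^l$, and $\epsilon>0$. Choose $n_0$ and a finite partition $P$ of $Y$ such that $\xi_0$ is $\epsilon$-measurable with respect to $(\pr_{n_0},P)$. Take $n\geq\max(n_0,l,k,1/\epsilon)$ and $\iota$ as in Definition \ref{well}. For some $p$, we have $\xi_0(x,y)=\xi_p(x,\iota(y))$ off a set of measure less than $2\epsilon$. In particular $t_p<2\epsilon$.

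Define a measure-preserving map $\kappa:X\times Y\to X\times F_n$ by
$$
\kappa(x,y)=\bigl(x,\ \iota(\alpha^{-\Psi_n(x)}y)+\pi_n\Psi_n(x)\bigr).
$$
Since $\Psi_n(x)\in\Sigma_n$, we have $\kappa(x,y)=(x,\iota(y))$ off a set of measure less than $\epsilon$. Moreover, wherever $\varphi(x)=\Psi_n(Tx)-\Psi_n(x)$, we have the exact identity
$$
\kappa(R_\alpha(x,y))=(T\ltimes\pi_n\varphi)(\kappa(x,y)).
$$
By (c) and (d), the map $\xi'_p\circ\kappa$ is an $O_n$-witness for $R_\alpha$, hence an $O_k$-witness. Its first $l$ coordinates agree with $\xi_0$ off a set of measure less than $6\epsilon$.
\end{proof}

It remains to prove (2). If $g$ conjugates $\alpha$ to $\alpha'$, then $\id\times g$ conjugates $R_\alpha$ to $R_{\alpha'}$. For the converse, fix $\gamma\in\Gamma$. By \eqref{mark}, along those $n$ with $\gamma_n=\gamma$ we have $R_\alpha^{m_n}\to\id\times\alpha^\gamma$, and the same holds for $\alpha'$. So an isomorphism from $R_\alpha$ to $R_{\alpha'}$ conjugates the action $\id\times\alpha$ to $\id\times\alpha'$. Since $\alpha$ and $\alpha'$ are ergodic, uniqueness of the ergodic decomposition gives $\alpha\cong\alpha'$.
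\end{proof}

The map $\alpha\mapsto R_\alpha$ is continuous. Combining Theorem \ref{skew} with Lemma \ref{select} gives the following.

\begin{corollary}\label{reduce}
For every scheme and every non-meager Borel set $C\subset G$, isomorphism of well approximable actions is Borel reducible to $\cong_C$.
\end{corollary}

Theorem \ref{main} is the case $\Gamma=\Z$.

\section{Generic transformations cannot be classified by CLI groups}\label{cli}

Recall that $x=^+y$ if the sequences of reals $x$ and $y$ have the same range. Foreman and Louveau observed that $=^+$ is the complexity of isomorphism for discrete spectrum \cite[Theorem 65]{Foreman}. The examples they require can be found in $\K$, and Theorem \ref{main} then moves them into any non-meager set.

\begin{proof}[Proof of Theorem \ref{lower}(1)]
Let $\mathbb T=\mathbb R/\Z$. For each $r$, the rotation of $\mathbb T^r$ by $a$ belongs to $\K$ for comeager many $a$. Indeed, the rotation by $(a_1/p_1,\dots,a_r/p_r)$, where the $p_i$ are distinct large primes and $p_i\nmid a_i$, cyclically permutes $p_1\cdots p_r$ small boxes. So each of the open conditions defining $\K$ holds for a dense set of $a$.

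By Mycielski's theorem \cite[19.1]{Kechris}, there is a Cantor set $L\subset\mathbb T$ such that every finite tuple of distinct points of $L$ satisfies no nontrivial integer relation and defines a rotation in $\K$. For an injective sequence $x\in L^\N$, let $R_x$ be the rotation of $\mathbb T^\N$ by $x$. Every finite partition is approximately measurable with respect to finitely many coordinates, so $R_x\in\K$.

The eigenvalue group of $R_x$ is generated by the range of $x$, and its intersection with $L$ is exactly that range. Hence $R_x\cong R_y$ if and only if $x$ and $y$ have the same range. The relation $=^+$ reduces to its restriction to injective sequences in a Cantor set: replace a countable set $A$ by $A\times\N$. Thus ${=^+}\leq_B{\cong_\K}\leq_B{\cong_C}$.

Finally, by a theorem of Hjorth \cite{Hjorth} (see \cite[Chapter 17]{Kanovei}), $=^+$ is not Borel reducible to any orbit equivalence relation of a CLI group.
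\end{proof}

\section{Analytic P-ideals lie below the generic problem}\label{ideals}

In this section we prove Theorem \ref{lower}(2). We present the ideal as a quotient of a group of measurable functions, in the spirit of Gao and Pestov \cite{GP}, and then turn this presentation into a family of well approximable actions.

For $s\subset\N$ write $s|j=s\cap[0,j)$. By Solecki's theorem \cite{Solecki}, an analytic P-ideal has the form
$$
I=\{s:\lim_j\varrho(s\setminus[0,j))=0\},
$$
where $\varrho$ is monotone and subadditive, $\varrho(\emptyset)=0$, and $\varrho(s)=\sup_j\varrho(s|j)$. Adding $\sum_{i\in s}2^{-i}$ to $\varrho(s)$ and truncating, we may assume that $0<\varrho(s)\leq1/8$ for $s\neq\emptyset$.

By induction on $\max s$, choose numbers $\beta(s)$ for finite $s$, with $\beta(\emptyset)=1$ and
$$
e^{-2\varrho(s)}\leq\beta(s)\leq e^{-\varrho(s)},
$$
such that $\beta(s)/\beta(s\setminus\{\max s\})$ is a dyadic rational in $(0,1]$. Note that $\beta(s)\geq3/4$. Choose also $\delta_j>0$ with
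\begin{equation}\label{deltas}
\sum_{i\geq j}\delta_i\leq\tfrac12\bigl(1-e^{-\varrho(\{j\})}\bigr)\leq\tfrac1{16}\quad\text{for all }j.
\end{equation}

\subsection{A space of random bits}
We construct finite $\mathbb F_2$-vector spaces $\Omega_j$ and powers of two $N_j$. The product $\Omega=\prod_j\Omega_j$ carries Haar measure $\mathbb P$. For $s\subset[0,j]$ and $i<N_j$ we define a function $e_{j,s,i}:\Omega\to\mathbb F_2$ depending on $\omega_0,\dots,\omega_j$. We put $e_{j,\emptyset,i}=0$, including for $j=-1$, where $N_{-1}=1$. For $s\neq\emptyset$, we call $e_{j,s,i}$ a \textbf{generator} of level $j$ and label $s$.

The space $\Omega_j$ is a direct sum of blocks, one for each generator of level $j$. On the block of $e_{j,s,i}$, fix two independent random variables: a uniform index $i'<N_{j-1}$ and a bit $\varepsilon$ with $\E(-1)^\varepsilon=\beta(s)/\beta(s|j)$. Define
$$
e_{j,s,i}=e_{j-1,s|j,i'}+\varepsilon.
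$$
For any finite $s$, define a function of $\omega_{<j}$ by
$$
M_j(s)=\frac{\beta(s)}{\beta(s|j)}\cdot\frac1{N_{j-1}}\sum_{i<N_{j-1}}(-1)^{e_{j-1,s|j,i}}.
$$
Given $\omega_{<j}$, the generators of level $j$ are independent, and $(-1)^{e_{j,s,i}}$ has conditional mean $M_j(s)$. It follows that $(M_j(s))_j$ is a martingale with $M_0(s)=\beta(s)$. In particular,
\begin{equation}\label{small}
\mathbb P(e_{j,s,i}\neq0)=\tfrac12(1-\beta(s))\leq\varrho(s).
\end{equation}

We choose $N_j$ so large that, for every finite list $s_1,\dots,s_r$ of finite sets,
\begin{equation}\label{LLN}
\E\Bigl|\prod_kM_{j+1}(s_k)-\prod_kM_j(s_k)\Bigr|\leq\delta_j.
\end{equation}
This is possible. Replacing $s$ by $s|(j+1)$ divides both $M_j(s)$ and $M_{j+1}(s)$ by the same constant in $(0,1]$, so only the finitely many sets $s\subset[0,j]$ matter. For each of the finitely many values of $\omega_{<j}$, the variable $M_{j+1}(s)$ is an average of $N_j$ independent signs with mean $M_j(s)$. It equals $M_j(s)$ if $|M_j(s)|=1$. Otherwise we use the law of large numbers and the equicontinuity of the functions $t\mapsto t^n$ at each point of $(-1,1)$. Note that the left side of \eqref{LLN} is zero if no $s_k$ meets $[0,j]$.

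Let $B_j$ be the $\mathbb F_2$-span of the constant $1$, the generators of level less than $j$, and the linear functionals of $\omega_0,\dots,\omega_{j-1}$.

\begin{lemma}\label{bias}
Let $b=c+\sum_{j<J}\bigl(u_j+\sum_{e\in\mathcal E_j}e\bigr)$, where $c$ is a constant, $u_j$ is a linear functional of $\omega_j$, and $\mathcal E_j$ is a set of generators of level $j$. Let $t$ be the symmetric difference of the labels $s_e$ of all these generators. Then
$$
\mathbb P(b\neq0)\geq\tfrac14\bigl(1-e^{-\varrho(t)}\bigr).
$$
\end{lemma}
\begin{proof}
Let $b_{<j}$ be the sum of $c$ and the terms of level less than $j$, and put
$$
h_j=(-1)^{b_{<j}}\prod_{k\geq j}\ \prod_{e\in\mathcal E_k}M_j(s_e).
$$
Then $h_J=(-1)^b$ and $h_0=\pm\Pi$, where $\Pi=\prod_e\beta(s_e)$. Suppose $u_j=0$. In $h_{j+1}$, replace $M_{j+1}$ by $M_j$ using \eqref{LLN}, and then condition on $\omega_{<j}$. This gives $|\E h_{j+1}-\E h_j|\leq\delta_j$. The difference is zero if no label meets $[0,j]$.

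Assume first that all $u_j$ vanish. We may assume that some generator occurs. Let $j_0$ be the least element of any label. By subadditivity and monotonicity, $\Pi\leq e^{-\varrho(t)}$ and $\Pi\leq e^{-\varrho(\{j_0\})}$. So \eqref{deltas} gives
$$
|\E(-1)^b|\leq\Pi+\sum_{j\geq j_0}\delta_j\leq\frac{1+\Pi}2,
$$
and hence $\mathbb P(b\neq0)\geq(1-\Pi)/4$, as required.

Otherwise, let $j$ be largest with $u_j\neq0$. The same replacements give
$$
|\E(-1)^b|\leq\tfrac1{16}+\E\Bigl|\E\bigl[(-1)^{u_j+\sum_{e\in\mathcal E_j}e}\bigm|\omega_{<j}\bigr]\Bigr|.
$$
The conditional expectation is a product over the blocks of $\Omega_j$. Take a block on which $u_j$ restricts to a nonzero functional $u$, and let $e$ be its generator. The corresponding factor is $0$ if $e\notin\mathcal E_j$. If $e\in\mathcal E_j$, it equals $\E[(-1)^u((-1)^e-1)\mid\omega_{<j}]$. The modulus of this is at most $1-M_j(s_e)$, whose mean is at most $1/4$. Thus $|\E(-1)^b|\leq5/16$, and $\mathbb P(b\neq0)\geq1/4$.
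\end{proof}

Applied to expansions of the zero function, Lemma \ref{bias} shows that $t$ depends only on the function $b$. We call it the \textbf{label} $\ell(b)$. The map $\ell$ is linear and sends $B_j$ onto the set of subsets of $[0,j)$. By construction, if $b\in B_{j+1}$ and we fix the value of $\omega_j$, then the section $b(\cdot,\omega_j)$ belongs to $B_j$ and has label $\ell(b)|j$.

\begin{lemma}\label{sections}
A set $s\subset\N$ belongs to $I$ if and only if there is a measurable $k:\Omega\to\mathbb F_2$ such that, for every $j$, almost every section $k(\cdot,\omega_{\geq j})$ belongs to $B_j$ and has label $s|j$.
\end{lemma}
\begin{proof}
If $s\in I$, choose $0=J_0<J_1<\cdots$ with $\varrho(s\setminus[0,J_r))\leq2^{-r}$. Let $e_r=e_{J_{r+1}-1,\,s\cap[J_r,J_{r+1}),\,0}$. By \eqref{small}, almost surely only finitely many $e_r$ are nonzero. Put $k=\sum_re_r$. For fixed $j$, all sufficiently long partial sums have sections of the required form, and therefore so does $k$.

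Conversely, suppose $k$ is given and $\epsilon>0$. For all large $J$, the function $k$ is $\epsilon$-measurable with respect to $\omega_{<J}$. So some section $b_J\in B_J$ of label $s|J$ satisfies $\mathbb P(b_J\neq k)\leq2\epsilon$. For $J'>J$, the function $b_J+b_{J'}$ has label $s\cap[J,J')$ and is nonzero with probability at most $4\epsilon$. By Lemma \ref{bias}, $\varrho(s\cap[J,J'))\to0$ as $J\to\infty$, uniformly in $J'$. Hence $s\in I$.
\end{proof}

\subsection{The actions}
Let $V_j$ be the kernel of $\ell$ in $B_j$, and let $V=\bigcup_jV_j$. Put $\Omega_{<j}=\Omega_0\times\dots\times\Omega_{j-1}$ and $A_j=\Omega_{<j}\times V_j$. The union $\Gamma$ of the increasing groups $A_j$ is an $\mathbb F_2$-vector space. It is a scheme with $F_n=Q_n=\Sigma_n=A_n$ and $\pi_n$ any linear projection onto $A_n$.

For $x\subset\N$, let
$$
Y_j^x=\Omega_{<j}\times\{b\in B_j:\ell(b)=x|j\}.
$$
The group $A_j$ acts simply transitively on $Y^x_j$ by addition in each of the two coordinates. The map $Y^x_{j+1}\to Y^x_j$ given by $(\omega_{\leq j},b)\mapsto(\omega_{<j},b(\cdot,\omega_j))$ is $A_j$-equivariant, so it preserves the uniform measures. Let $Y^x$ be the inverse limit, with points written $(\omega,(b_j)_j)$. An element of $A_j$ acts on $Y^x$ through its actions on the $Y^x_n$ with $n\geq j$.

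This defines an action $\alpha_x$ of $\Gamma$. It is well approximable, since the projections $Y^x\to Y^x_n\cong A_n$ are exactly $A_n$-equivariant. By enumerating the fibers of the bonding maps, we identify all the spaces $Y^x$ with one product of finite sets, in such a way that $x\mapsto\alpha_x$ is continuous. By Corollary \ref{reduce}, the next lemma finishes the proof of Theorem \ref{lower}(2).

\begin{lemma}
$\alpha_x\cong\alpha_y$ if and only if $x\Delta y\in I$.
\end{lemma}
\begin{proof}
If $x\Delta y\in I$, take $k$ from Lemma \ref{sections}. Then
$$
(\omega,(b_j)_j)\mapsto\bigl(\omega,(b_j+k(\cdot,\omega_{\geq j}))_j\bigr)
$$
is an isomorphism from $\alpha_x$ to $\alpha_y$.

Conversely, let $\Phi$ be an isomorphism. Since $V_j$ acts transitively on the possible values of $b_j$, the $V$-invariant functions are exactly the functions of $\omega$. So $\Phi$ induces an automorphism of $(\Omega,\mathbb P)$ commuting with the dense subgroup $\bigoplus_j\Omega_j$. Such an automorphism is a translation, say by $\tau$. Write $\Phi(\omega,(b_j))=(\omega+\tau,(b'_j))$.

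We show that $\tau$ has finite support. The coordinates $b_0$ and $b_0'$ are bits, and we put $H=(-1)^{b_0+b'_0}$. The element $1\in V_0$ flips both bits, so it fixes $H$ and the conditional expectation $H_i$ of $H$ on $Y^x_i$. Choose $i$ with $H_i\neq0$. Let $j\geq i$, and let $u\in V_{j+1}$ be a linear functional of $\omega_j$. It acts on $b_i$ by adding the constant $u(\omega_j)$, so it fixes $H_i$. It changes $b_0$ by $u(\omega_j)$ and $b'_0$ by $u(\omega_j+\tau_j)$, so it multiplies $H$ by $(-1)^{u(\tau_j)}$. As $\langle H,H_i\rangle\neq0$, we get $u(\tau_j)=0$. Hence $\tau_j=0$ for all $j\geq i$.

Composing $\Phi$ with an element of $\Gamma$, we may now assume that $\tau=0$. Put $k_j=b_j+b'_j\in B_j$. It has label $(x\Delta y)|j$, and $k_j=k_{j+1}(\cdot,\omega_j)$. Each $k_n$ is $V_n$-invariant and, together with $\omega$, determines $k_j$ for $j\leq n$. So $k_j$ is $V$-invariant, and hence is a function of $\omega$. It is also $\Omega_{<j}$-invariant, so it depends only on $\omega_{\geq j}$. Therefore the sections of $k=k_0$ are the functions $k_j(\omega_{\geq j})$, and Lemma \ref{sections} gives $x\Delta y\in I$.
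\end{proof}

\section{There is no nontrivial invariant modulo $\ell^p$}\label{trivial}

Theorem \ref{lp} is the case $R_k=\{(y,y'):\|y-y'\|_p\leq2^k\}$ of the following result.

\begin{theorem}
Let $E=\bigcup_kR_k$ be an equivalence relation on a Polish space, where the $R_k$ are closed, reflexive and symmetric, and $R_k\circ R_k\subset R_{k+1}$. Then every invariant $f$ with values in $E$ is generically trivial.
\end{theorem}
\begin{proof}
Write $g\cdot T=gTg^{-1}$. Let $f$ be continuous on a dense $G_\delta$ set $C_0$. Let $C$ be the comeager set of $T\in C_0$ such that $g\cdot T\in C_0$ for comeager many $g$. By Baire's theorem there are $k$ and nonempty open sets $U,V_0\subset G$ such that $f(T)R_kf(g\cdot T)$ whenever $T\in U\cap C_0$, $g\in V_0$ and $g\cdot T\in C_0$.

Choose a nonempty open $V_1$ and a neighborhood $V$ of the identity with $V_1V^{-1}\subset V_0$. Then
\begin{equation}\label{step}
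f(T)\,R_{k+1}\,f(g\cdot T)\quad\text{whenever }g\in V\text{ and }T,\,g\cdot T\in U\cap C,
\end{equation}
because both points are $R_k$-related to $f(h\cdot T)$ for generic $h\in V_1$. Choose $l$ and $M$ such that $V$ contains every $g$ with $\mu(\pr_l\circ g\neq\pr_l)\leq1/M$. Increasing $l$ and shrinking $U$, we may assume that $U$ is defined by a convex open condition on the law of $(\pr_l,\pr_l\circ T)$.

Let $T,S\in U\cap C$ and $m\geq l$. On $W=[0,1]\times X\times X$, let $R=\id\times T\times S$. For $0\leq i\leq M$, put $\xi_i(t,x,y)=\pr_m(x)$ if $t\geq i/M$, and $\xi_i(t,x,y)=\pr_m(y)$ otherwise. Write $\xi_i=\pr_m\circ g_i$ with $g_i:W\to X$ an isomorphism, and let $T_i=g_iRg_i^{-1}$. The law of $(\pr_m,\pr_m\circ T_i)$ is the convex combination, with weights $1-i/M$ and $i/M$, of the corresponding laws for $T$ and $S$. So $T_i\in U$. Also $g_{i+1}g_i^{-1}\in V$.

After an arbitrarily small perturbation of $R$, all the $T_i$ lie in $U\cap C$. Then \eqref{step} gives $f(T_0)R_{k+1+M}f(T_M)$. Letting $m\to\infty$ and the perturbation tend to zero, we have $T_0\to T$ and $T_M\to S$. Hence $f(T)R_{k+1+M}f(S)$. So the preimage of some $E$-class is non-meager. Being invariant, it is comeager.
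\end{proof}

\section{A triangle inequality for joinings}

Call $T\in G$ \textbf{good} if it is ergodic and the weak operator closure of the powers of its Koopman operator $U_T$ contains $(I+U_T)/2$. This is an invariant $G_\delta$ condition. Chacon's transformation satisfies it (see \cite{PR}), so the generic transformation is good. A good transformation is weakly mixing, because an eigenvalue $z$ must satisfy $|1+z|=2$.

The next lemma is known; see \cite{PR,LPR}. We include its short proof.

\begin{lemma}\label{CS}
The maximal spectral type $\sigma$ of a good transformation is singular to $\sigma_1*\sigma_2$ for all continuous measures $\sigma_1,\sigma_2$ on the circle.
\end{lemma}
\begin{proof}
Let $z^{n_k}\to(1+z)/2$ weakly in $L^2(\sigma)$. Passing to a subsequence, assume that $z^{n_k}\to u_i$ weakly in $L^2(\sigma_i)$. If the lemma fails, then $u_1(z)u_2(w)=(1+zw)/2$ on a set of positive $\sigma_1\otimes\sigma_2$-measure. This set contains a rectangle $\{z,z'\}\times\{w,w'\}$ with $z\neq z'$ and $w\neq w'$. But then
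$$
0=(1+zw)(1+z'w')-(1+zw')(1+z'w)=(z-z')(w-w'),
$$
a contradiction.
\end{proof}

Lema\'nczyk, Parreau and Roy \cite{LPR} showed that this spectral property implies \emph{joining primeness}, and Peng \cite[Section 5]{Peng} showed that a generic transformation cannot be non-disjoint from both of two disjoint ergodic systems. We need a quantitative statement of this kind, in which the two outer systems are arbitrary.

\begin{theorem}\label{triangle}
Let $(Z,\zeta)$ be a good system, and let $(A,\mu_A)$ and $(B,\mu_B)$ be any probability-preserving systems on standard spaces. Every joining $\lambda$ of $A$, $Z$ and $B$ satisfies
$$
\theta(\lambda_{AB})\leq\theta(\lambda_{AZ})+\theta(\lambda_{ZB}).
$$
\end{theorem}
\begin{proof}
Let $\eta=\lambda_{AB}\wedge(\mu_A\otimes\mu_B)$, which we may assume to be nonzero, and let $\lambda'=(d\eta/d\lambda_{AB})\lambda$. Then $\lambda'\leq\lambda$ is invariant and has marginal $\eta$ on $A\times B$. By ergodicity, its marginal on $Z$ is a multiple of $\zeta$.

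Let $s$ and $t$ be the factor maps of $A$ and $B$ onto the factors generated by their eigenfunctions. Let $\mu_A^s$ and $\mu_B^t$ be the conditional measures, and let $\bar\eta$ be the image of $\eta$ under $(s,t)$. Since $Z$ is weakly mixing, the image of $\lambda'$ under $(s,t,z)$ is $\bar\eta\otimes\zeta$. Disintegrate $\lambda'$ over this image into probability measures $\lambda^{stz}$ on $A\times B$.

Let $f$ and $g$ be bounded functions on $A$ and $B$ with $\E[f\mid s]=0$ and $\E[g\mid t]=0$. They have continuous spectral measures $\sigma_f$ and $\sigma_g$. The natural map $L^2(\mu_A\otimes\mu_B)\to L^2(\lambda')$ is an equivariant contraction. So the spectral measure of $f\otimes g$ in $L^2(\lambda')$ is absolutely continuous with respect to $\sigma_f*\sigma_g$. By Lemma \ref{CS}, $f\otimes g$ is orthogonal to all functions of $z$.

The same holds after multiplying $f$ and $g$ by bounded functions of $s$ and $t$, respectively. Hence $\int f\otimes g\,d\lambda^{stz}=0$ almost everywhere. Apply this to $f=1_E-\mu^s_A(E)$ and $g=1_F-\mu_B^t(F)$, with $E$ and $F$ in countable generating algebras. We obtain
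$$
0\leq\lambda^{stz}(E\times F)=\lambda_A^{stz}(E)\mu_B^t(F)+\mu_A^s(E)\lambda_B^{stz}(F)-\mu_A^s(E)\mu_B^t(F).
$$

Let $w_A(s,t,z)\in[0,1]$ be the largest $w$ with $\lambda_A^{stz}\geq w\mu_A^s$. It is the infimum of the ratios $\lambda_A^{stz}(E)/\mu_A^s(E)$. Define $w_B$ in the same way. Dividing the last inequality by $\mu_A^s(E)\mu_B^t(F)$ gives $w_A+w_B\geq1$.

The functions $w_A$ and $w_B$ are invariant, so by weak mixing they do not depend on $z$. The measure
$$
\Bigl(\int w_A(s,t)\,\mu_A^s\,d\bar\eta(s,t)\Bigr)\otimes\zeta
$$
is therefore bounded above by $\lambda'_{AZ}\leq\lambda_{AZ}$. It is also bounded above by $\mu_A\otimes\zeta$. Thus $\theta(\lambda_{AZ})\geq\int w_A\,d\bar\eta$, and similarly $\theta(\lambda_{ZB})\geq\int w_B\,d\bar\eta$. The sum of these two integrals is at least the mass of $\eta$, which is $\theta(\lambda_{AB})$.
\end{proof}

\section{A positive result}

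We now prove Theorem \ref{positive}. The plan is to turn Theorem \ref{triangle} into a sequence of continuous pseudometrics which tend to zero on generic non-disjoint pairs, but not on the generic pair.

Let $\mathcal P$ be the compact space of shift-invariant probability measures on $X^\Z$, with a compatible metric $d_{\mathcal P}$. We view $T\in G$ as the element of $\mathcal P$ given by the law of $(T^nx)_{n\in\Z}$. This map is continuous, and the resulting shift is isomorphic to $T$.

Fix a refining sequence $(\mathcal C_k)$ of finite clopen partitions generating the Borel sets of $X^\Z$. For a joining $\lambda$ of two elements of $\mathcal P$, put
$$
\theta_k(\lambda)=\sum_{E,F\in\mathcal C_k}\min\bigl(\lambda(E\times F),\lambda_1(E)\lambda_2(F)\bigr).
$$
The functions $\theta_k$ are continuous and decrease to $\theta$.

\begin{lemma}\label{finite}
Let $Z$ be good, $k\in\N$ and $\delta>0$. There are $k'$ and a closed neighborhood $H$ of $Z$ in $\mathcal P$ such that every invariant probability measure $\lambda$ on $(X^\Z)^3$ with $\lambda_2\in H$ satisfies
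$$
\theta_{k'}(\lambda_{13})\leq\theta_k(\lambda_{12})+\theta_k(\lambda_{23})+\delta.
$$
\end{lemma}
\begin{proof}
Otherwise the decreasing compact sets
$$
\{\lambda:d_{\mathcal P}(\lambda_2,Z)\leq1/n,\ \ \theta_n(\lambda_{13})\geq\theta_k(\lambda_{12})+\theta_k(\lambda_{23})+\delta\}
$$
are all nonempty. A point of their intersection contradicts Theorem \ref{triangle}.
\end{proof}

Fix a dense sequence $Z_1,Z_2,\dots$ of good transformations. By Lemma \ref{finite}, there are $k_1<k_2<\cdots$ and closed neighborhoods $H_j$ of $\{Z_1,\dots,Z_j\}$ such that, with $\vartheta_j=\theta_{k_j}$,
\begin{equation}\label{onestep}
\vartheta_{j+1}(\lambda_{13})\leq\vartheta_j(\lambda_{12})+\vartheta_j(\lambda_{23})+2^{-j}\quad\text{whenever }\lambda_2\in H_j.
\end{equation}
Put $K_m=\bigcap_{2^m\leq j<2^{m+1}}H_j$. Let $C$ be the set of good transformations which lie in the interior of $K_m$ for infinitely many $m$. It is a dense $G_\delta$ subset of $G$.

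For $p,p'\in\mathcal P$ and $n\geq1$, let $c_n(p,p')$ be the minimum of
$$
\vartheta_{2^{\min(m,m')}}(\lambda)+2^{-m}+2^{-m'}
$$
over all joinings $\lambda$ of $p$ and $p'$ and all $1\leq m,m'\leq n$ with $p\in K_m$ and $p'\in K_{m'}$. If there are no such $m,m'$, let $c_n(p,p')=\infty$. The function $c_n$ is symmetric and at least $2^{-n}$. By compactness it is lower semicontinuous.

\begin{lemma}\label{tozero}
If $T,S\in C$ are not disjoint, then $c_n(T,S)\to0$.
\end{lemma}
\begin{proof}
There is an ergodic joining $\lambda$ of $T$ and $S$ other than the product. The product is also ergodic, so the two are mutually singular and $\vartheta_j(\lambda)\to0$. Now use that $T\in K_m$ and $S\in K_{m'}$ for arbitrarily large $m$ and $m'$.
\end{proof}

The next lemma is the key step. Each use of \eqref{onestep} passes to a finer partition, and the long windows in the definition of $K_m$ leave room to schedule all these uses.

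\begin{lemma}\label{chain}
If $r\geq1$ and $\sum_{i=1}^rc_n(p_{i-1},p_i)\leq1/2$, then $p_0$ and $p_r$ are not disjoint.
\end{lemma}
\begin{proof}
For each $i$, choose a joining and two levels $m,m'$ attaining $c_n(p_{i-1},p_i)$, and give the pair $(i-1,i)$ the \emph{time} $2^{\min(m,m')}$. By taking relative products, glue these joinings to a joining $\lambda$ of $p_0,\dots,p_r$.

For $0<i<r$, let $m_i$ be the larger of the two levels assigned to $p_i$. Then $p_i\in K_{m_i}$ and $\sum_i2^{-m_i}\leq1/2$. So fewer than $2^m$ indices have $m_i=m$, and we can choose distinct integers $j_i$ with $2^{m_i}\leq j_i<2^{m_i+1}$.

Delete the indices $0<i<r$ one at a time, in increasing order of $j_i$. When $i$ is deleted, its two current neighbors $a$ and $b$ become consecutive, and we give $(a,b)$ the time $j_i+1$. At that moment both $(a,i)$ and $(i,b)$ have time at most $j_i$. Indeed, an original pair containing $i$ has time at most $2^{m_i}$, and a pair created earlier has time $j_{i'}+1$ with $j_{i'}<j_i$. Since $p_i\in H_{j_i}$, inequality \eqref{onestep} shows that the sum
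$$
\sum_{(a,b)\text{ consecutive}}\vartheta_{{\rm time}(a,b)}(\lambda_{ab})
$$
increases by at most $2^{-j_i}\leq2^{-m_i}$ at this deletion.

At the end only $(0,r)$ remains. So $\theta(\lambda_{0r})\leq\sum_ic_n(p_{i-1},p_i)\leq1/2$, and $\lambda_{0r}$ is not the product joining.
\end{proof}

For $L>0$, let $\rho_n^L$ be the largest pseudometric on $\mathcal P$ bounded above by both $c_n$ and $Ld_{\mathcal P}$. It is the infimum of the costs of finite paths, where each step costs either $c_n$ or $Ld_{\mathcal P}$. It is continuous.

\begin{lemma}\label{apart}
If $S,S'\in G$ are disjoint and $n$ is fixed, then $\rho_n^L(S,S')\geq1/2$ for all large $L$.
\end{lemma}
\begin{proof}
Otherwise, for a sequence $L\to\infty$ there are paths from $S$ to $S'$ of cost less than $1/2$. Each has at most $2^n$ steps of type $c_n$, and its other steps have total $d_{\mathcal P}$-length less than $1/L$. Pass to a subsequence along which the number $r$ of steps of type $c_n$ is constant and their endpoints converge. If $r=0$, then $S=S'$, which is impossible for a disjoint pair. If $r\geq1$, lower semicontinuity gives a chain from $S$ to $S'$ which contradicts Lemma \ref{chain}.
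\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
Fix a dense sequence $(S_i,S'_i)$ of disjoint pairs in $G\times G$. By Lemma \ref{apart}, choose $L_n$ such that $\rho_n=\rho_n^{L_n}$ satisfies $\rho_n(S_i,S'_i)\geq1/2$ for all $i\leq n$. For each $N$, the open set $\bigcup_{n\geq N}\{\rho_n>1/3\}$ is then dense in $G\times G$. So the set
$$
M=\{(T,S):\rho_n(T,S)\to0\}
$$
is meager. By Lemma \ref{tozero}, it contains all non-disjoint pairs of elements of $C$.

Let $P_n\subset\mathcal P$ be a finite $1/n$-net for $\rho_n$. Define a continuous map
$$
f_0(T)=\bigl(\min(1,\rho_n(T,p))\bigr)_{n\geq1,\ p\in P_n},
$$
and identify its index set with $\N$. The largest difference between the coordinates of $f_0(T)$ and $f_0(S)$ in the $n$th block lies between $\min(1,\rho_n(T,S))-2/n$ and $\rho_n(T,S)$. Hence $f_0(T)-f_0(S)\in c_0$ if and only if $(T,S)\in M$.

Take $D$ and $s:D\to C$ from Lemma \ref{select}. Define $f=f_0\circ s$ on $D$, and $f=0$ off $D$. If $T,S\in D$ are not disjoint, for instance if they are isomorphic, then $s(T)$ and $s(S)$ are not disjoint, so $f(T)-f(S)\in c_0$. Since $D$ is invariant, this proves (1).

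For $T\in C\cap D$ we have $f(T)-f_0(T)\in c_0$. So if $P$ is the preimage under $f$ of a coset of $c_0$, then $(P\cap C\cap D)^2\subset M$. The set $P$ is Borel, and it is meager by the Kuratowski--Ulam theorem. This proves (2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ageev} O.~N. Ageev. The generic automorphism of a Lebesgue space is conjugate to a $G$-extension for any finite abelian group $G$. \emph{Dokl. Akad. Nauk}, 374:439--442, 2000.

\bibitem{AP} S.~Allison and A.~Panagiotopoulos. Dynamical obstructions to classification by (co)homology and other TSI-group invariants. \emph{Trans. Amer. Math. Soc.}, 374:8793--8811, 2021.

\bibitem{OPEN} J.~Buzzi, N.~Chandgotia, M.~Foreman, S.~Gao, F.~Garc\'ia-Ramos, A.~Gorodetski, F.~Le Ma\^{i}tre, F.~Rodr\'iguez-Hertz, and M.~Sabok. Open questions in descriptive set theory and dynamical systems. arXiv:2305.00248.

\bibitem{dJ} A.~del Junco. Disjointness of measure-preserving transformations, minimal self-joinings and category. In \emph{Ergodic Theory and Dynamical Systems I}, Progr. Math. 10, pages 81--89. Birkh\"auser, 1981.

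\bibitem{Foreman} M.~Foreman. A descriptive view of ergodic theory. In \emph{Descriptive Set Theory and Dynamical Systems}, London Math. Soc. Lecture Note Ser. 277. Cambridge Univ. Press, 2000.

\bibitem{FRW} M.~Foreman, D.~Rudolph, and B.~Weiss. The conjugacy problem in ergodic theory. \emph{Ann. of Math.}, 173:1529--1586, 2011.

\bibitem{FW} M.~Foreman and B.~Weiss. An anti-classification theorem for ergodic measure preserving transformations. \emph{J. Eur. Math. Soc.}, 6:277--292, 2004.

\bibitem{GP} S.~Gao and V.~Pestov. On a universality property of some abelian Polish groups. \emph{Fund. Math.}, 179:1--15, 2003.

\bibitem{Hjorth} G.~Hjorth. Orbit cardinals: on the effective cardinalities arising as quotient spaces of the form $X/G$ where $G$ acts on a Polish space $X$. \emph{Israel J. Math.}, 111:221--261, 1999.

\bibitem{Kanovei} V.~Kanovei. \emph{Borel Equivalence Relations: Structure and Classification}. Amer. Math. Soc., 2008.

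\bibitem{KSZ} V.~Kanovei, M.~Sabok, and J.~Zapletal. \emph{Canonical Ramsey Theory on Polish Spaces}. Cambridge Univ. Press, 2013.

\bibitem{KS} A.~B. Katok and A.~M. Stepin. Approximations in ergodic theory. \emph{Russian Math. Surveys}, 22(5):77--102, 1967.

\bibitem{Kechris} A.~S. Kechris. \emph{Classical Descriptive Set Theory}. Springer, 1995.

\bibitem{Global} A.~S. Kechris. \emph{Global Aspects of Ergodic Group Actions}. Amer. Math. Soc., 2010.

\bibitem{LPR} M.~Lema\'nczyk, F.~Parreau, and E.~Roy. Joining primeness and disjointness from infinitely divisible systems. \emph{Proc. Amer. Math. Soc.}, 139:185--199, 2011.

\bibitem{Melleray} J.~Melleray. Extensions of generic measure-preserving actions. \emph{Ann. Inst. Fourier}, 64:607--623, 2014.

\bibitem{Peng} B.~Peng. The unbalanced graph of the conjugacy relation of ergodic measure-preserving transformations. arXiv:2510.04989.

\bibitem{PR} A.~A. Prikhod'ko and V.~V. Ryzhikov. Disjointness of the convolutions for Chacon's automorphism. \emph{Colloq. Math.}, 84/85:67--74, 2000.

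\bibitem{Shani} A.~Shani. The finite Friedman--Stanley jumps: generic dichotomies for Borel homomorphisms. arXiv:2405.18360.

\bibitem{Solecki} S.~Solecki. Analytic ideals and their applications. \emph{Ann. Pure Appl. Logic}, 99:51--72, 1999.

\end{thebibliography}
\end{document}
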